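# Open Schoen–Yau–Schick manifolds and non-compact domination in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $n\ge3$ an open Schoen–Yau–Schick (SYS) manifold has no complete metric of positive scalar curvature, and a weakly SYS manifold has no complete metric of uniformly positive scalar curvature. The main tool is an exhaustion theorem for arbitrary complete Riemannian manifolds. It also shows that every compact part of a complete manifold of positive scalar curvature embeds isometrically in a closed manifold of the same dimension with positive scalar curvature. This proves Gromov's non-compact domination conjecture in all dimensions.

## 1. Introduction

We write $R$ for scalar curvature and PSC for $R>0$. A *domain* is a compact codimension-zero submanifold with smooth boundary. Its mean curvature is $H=\operatorname{div}\nu$, where $\nu$ is the outward normal. Homology has integer coefficients.

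### Definitions

Let $M^n$ be connected and oriented, with $n\ge3$, and put $k=n-2$. Let $B_1,\dots,B_k\subset M$ be possibly empty sets with compact boundary, and put $V=M\setminus\bigcup B_i$. Given classes
$$\beta_i\in H^1(M,\partial_\infty B_i):=\varinjlim_{K\text{ compact}}H^1(M,B_i\setminus K),$$
let
$$\tau=[M]\frown(\beta_1\smile\dots\smile\beta_k)\in H_2(M,\partial_\infty V):=H_2\big(\varprojlim_K C_*(M,V\setminus K)\big).$$
Let $\tau_K$ be the image of $\tau$ in $H_2(M,V\setminus K)$. Call $\tau$ *spherical* if every $\tau_K$ is a sum of classes of maps $S^2\to M$ and $(D^2,S^1)\to(M,V\setminus K)$. Call it *strongly spherical* if every $\tau_K$ comes from $\pi_2(M)$.

Shi, Wang, Wu and Zhu [SWWZ] call $M$ *SYS* if there are such data, with $B_2=\dots=B_k=\emptyset$, for which $\tau$ is not spherical. They call $M$ *weakly SYS* if there are such data for which $\tau$ is not strongly spherical. They test $\tau$ relative to all open sets that differ from $V$ by a precompact set, which is equivalent. As in their proof, the relative Hurewicz image means the subgroup generated over all base points.

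### Previous results

- For $3\le n\le7$, SYS manifolds have no complete PSC metric, and weakly SYS manifolds have no complete metric with $\inf R>0$ [SWWZ].
- Bi, Hao, He, Shi and Zhu [BHHSZ, Lemma 5.6] extended the first statement to $n\le11$ when all the $B_i$ are empty.
- Jia [J], building on Bi and Zhu [BZ], proved the obstruction for *closed* SYS manifolds in all dimensions. Jia also treats complete manifolds that have $\inf R>0$ and a proper, globally Lipschitz map to $\mathbb R^{n-2}$.
- For $3\le n\le7$, Chen [C, Proposition 1.11], using a method of Wang and Zhu [WZ], showed that a complete orientable PSC manifold is exhausted by domains carrying PSC metrics with minimal boundary.

### New results

**Theorem A.** *Let $n\ge3$ be arbitrary, and let $M$, $B_i$, $\beta_i$, $\tau$ be as above.*

*(a) If $M$ has a complete PSC metric, then $\tau$ is spherical.*

*(b) If $M$ has a complete metric with $\inf R>0$, then $\tau$ is strongly spherical.*

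This removes the dimension restriction from both main theorems of [SWWZ], with no assumption on the geometry at infinity. It also allows each $\beta_i$ its own support condition. For example, if $N$ is a closed SYS manifold of any dimension, then neither $N\times\mathbb R$ nor any connected sum $N\#X$ with $X$ oriented has a complete PSC metric.

**Theorem B.** *Let $(M^n,g)$, $n\ge3$, be complete, connected, non-compact and PSC, and let $K\subset M$ be compact. There is a domain $\Omega\supset K$ with a conformal metric that equals $g$ near $K$ and has $R>0$ and $H>0$. The double of $\Omega$ has a smooth PSC metric equal to $g$ on $K$.*

This extends Chen's result to all dimensions, and in addition leaves the metric on $K$ unchanged.

**Corollary C.** *Let $n\ge 3$, let $M^n$ be a connected oriented manifold with a complete PSC metric, and let $N^n$ be closed, connected and oriented. If $f:M\to N$ is locally constant outside a compact set, then some closed oriented PSC manifold maps to $N$ with degree $\deg f$.*

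This is Gromov's non-compact domination conjecture [G2, §4.7]. For $n\le7$ it also follows from [C]. The corollary covers the quasi-proper maps of [SWWZ] as well: compose such a map with a degree-one self-map of $N$ that collapses small balls around the finitely many limit values at infinity.

A recent preprint [O] states that closed PSC manifolds are rationally inessential. Granting that result, Corollary C shows that $N\#X$ has no complete PSC metric when $N$ is closed, oriented and aspherical and $X$ is oriented. For $3\le n\le5$ this is due to [CCZ]. We do not use [O] elsewhere.

Theorems A and B rest on a statement with no curvature hypothesis.

**Theorem D.** *Let $(M^n,g)$, $n\ge3$, be complete, connected and non-compact. Let $K\subset M$ be compact, let $\varepsilon>0$, and let $q>0$ be a continuous function on $M$. There are a connected domain $\Omega\supset K$ and a function $b\in C^\infty(\partial\Omega)$ such that $H+b>0$, $\int_{\partial\Omega}b\ge-\varepsilon$, and*
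$$\int_{\partial\Omega}b\,\psi^2\le(1+\varepsilon)\int_\Omega|\nabla\psi|^2+\int_\Omega q\,\psi^2\qquad\text{for all }\psi\in C^\infty(\Omega).\tag{1}$$

### Method and credit

We cut $M$ along one of Gromov's $\mu$-bubbles [G2], using a shielding function as in [LUY]. When the bubble is smooth, its minimality gives (1). This mechanism appears in dual form, as a calibration, in [WZ] and [C].

For $n\ge8$ the bubble may be singular, and smoothing it may destroy (1). We therefore change the prescribed mean curvature near a singular point, minimize again, and repeat. The resulting bubbles are nested. A theorem of Chodosh, Mantoulidis and Schulze [CMS] then shows that all the changes occur on a very thin set. At the end, the bubble is strongly mean convex near every singular point, and it can be smoothed where the test functions vanish.

Section 5 adapts the conformal blow-up descent of [BHHSZ], [BW] and [BZ]. We prove the version we need in full, because it requires a spectral hypothesis and a diameter bound. Our proofs of Theorems A, B, D and Corollary C thus depend on none of the 2026 preprints cited here.

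According to [C], Wang and Zhu have extended their theorem on quadratic curvature decay to all dimensions. That theorem assumes a quadratic lower bound for $R$. I have not seen the extension, and its treatment of singularities may overlap with Section 2.

## 2. Tools from geometric measure theory

A set $E$ is a *$\Lambda$-minimizer* in an open subset $O$ of a Riemannian $n$-manifold if
$$\operatorname{Per}(E;B)\le\operatorname{Per}(E';B)+\Lambda t^n$$
whenever $B\Subset O$ is a ball of radius $t\le1/\Lambda$ and $E\triangle E'\Subset B$. We take $E$ closed, with $\partial E$ the support of its perimeter measure. Minimizers of the functionals below are $\Lambda$-minimizers away from their constraints, and their regular parts are smooth.

We use three facts. The first two are standard [M, T].

**(F1)** The set $\partial E$ is a $C^1$ hypersurface outside a closed set $\operatorname{Sing}E$. This set has Hausdorff dimension at most $n-8$ and is empty if $n\le7$. A boundary point touched by a ball contained in $E$ is regular.

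**(F2)** Sequences of $\Lambda$-minimizers subconverge in $L^1_{\rm loc}$, also when the metrics converge smoothly. The boundaries converge locally in the Hausdorff sense, and limits of singular points are singular. If $\Lambda\to0$, the limit minimizes perimeter.

**(F3)** If a family of perimeter minimizers in $\mathbb R^n$ is totally ordered by inclusion, then the union of their singular sets has Hausdorff dimension at most $n-8$.

For (F3), the boundaries are connected [BG], so any two are equal or disjoint [S]. The dimension bound for a family of pairwise disjoint minimizing boundaries is [CMS, Theorem 1.5].

In the next two lemmas, $n\ge8$, $A\subset O$ is compact, and
$$Z=A\cap\bigcup_{E\in\mathcal E}\operatorname{Sing}E,$$
where $\mathcal E$ is a family of $\Lambda$-minimizers in $O$ that is totally ordered by inclusion. The constants $c_n,C_n>0$ depend **only on $n$**.

**Lemma 1.** *There is $r_0=r_0(O,g,A,\Lambda)>0$ such that, for $0<r\le\ell\le r_0$, an $r$-separated subset of $Z$ has at most $C_n(\ell/r)^{n-7}$ points in any ball of radius $\ell$.*

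*Proof.* Put $s=n-7$. We claim that there are $\theta=\theta(n)>0$ and $r_0$ as above with the following property. For $x\in Z$ and $\ell\le2r_0$, the set $Z\cap B_\ell(x)$ is covered by finitely many open balls centred in $Z$ whose radii satisfy
$$\ell_i\ge\theta\ell,\qquad\sum\ell_i^s\le\ell^s/2.$$

Otherwise, for each $j$ there are data $(O,g,A,\Lambda)$ for which the claim with $\theta=1/j$ fails at arbitrarily small scales. Rescale such counterexamples so that $\ell=1$. We may arrange that the metrics converge to the Euclidean metric and that $\Lambda_j\to0$.

Consider the sets of pairs $(E,z)$ with $E\in\mathcal E_j$ and $z\in Z_j\cap\operatorname{Sing}E\cap\bar B_1$. After passing to a subsequence, they converge in the Kuratowski sense in the separable metric space $L^1_{\rm loc}\times\bar B_1$. By (F2), the sets $E$ occurring in the limit form a totally ordered family of perimeter minimizers. The points $z$ occurring in the limit form a compact set $Z_\infty$ of singular points of that family. Every neighbourhood of $Z_\infty$ contains $Z_j\cap B_1$ for large $j$.

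By (F3), $Z_\infty$ is covered by finitely many open balls with $\sum(2\ell_i)^s\le1/2$. Recentre these balls in $Z_j$ and double their radii. For large $j$ this is a contradiction, so the claim holds.

Now start with a ball of radius $2\ell$ centred in $Z$, and apply the claim repeatedly to every ball of radius greater than $r/2$. We end with a cover by balls whose radii lie in $[\theta r/2,r/2]$ and whose $s$-th powers sum to at most $(2\ell)^s$. Each of these balls contains at most one point of an $r$-separated set. ∎

**Lemma 2.** *After decreasing $r_0$, the following holds. Let $r\le r_0/4$, let $P\subset Z$ be $r$-separated, and put $\delta_P=1+\operatorname{dist}(\cdot,P)/r$. There is a non-negative function $W=W_{P,r}\in C_c^\infty(O)$, supported within distance $r_0$ of $A$, such that*
$$W\le C_n\delta_P^{-3},\qquad r|\nabla W|\le C_n\delta_P^{-4},\qquad W\ge c_n\ \text{ on }\{\delta_P\le3\},\tag{2}$$
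$$\operatorname{tr}_\Pi\nabla^2W\le-c_nr^{-2}\delta_P^{2-n}+Cr^3\tag{3}$$
*for all tangent subspaces $\Pi$ of dimension $n-1$ or $n$. Here $C=C(O,g,A,\Lambda)$. At a fixed positive distance from $Z$, every derivative of $W$ is $O(r^3)$.*

*Proof.* Write $d_p=\operatorname{dist}(\cdot,p)$. Take $r_0\le1$ so small that, for every $p\in A$, we have $B_{r_0}(p)\Subset O$, the function $d_p^2$ is smooth on this ball, and $\operatorname{tr}_\Pi\nabla^2(d_p^2/2)\ge n-3/2$ there. Let $\omega$ be a cutoff that equals $1$ on $[0,1/2]$ and is supported in $[0,1)$. Set
$$W=\sum_{p\in P}\omega(d_p/r_0)\,w_p,\qquad w_p=(1+d_p^2/r^2)^{-(n-4)/2}.$$

Fix a point. By Lemma 1, at most $C_n(2^j\delta_P)^{n-7}$ non-zero terms satisfy $2^j\delta_P\le1+d_p/r<2^{j+1}\delta_P$. Each such term is at most $C_n(2^j\delta_P)^{4-n}$ and has gradient at most $C_nr^{-1}(2^j\delta_P)^{3-n}$. Summing over $j\ge0$ gives the upper bounds in (2). The nearest point of $P$ gives the lower bound.

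Next,
$$\nabla^2w_p=-\frac{n-4}{r^2}\Big(1+\frac{d_p^2}{r^2}\Big)^{-\frac{n-2}2}\Big[\nabla^2\frac{d_p^2}2-\frac{(n-2)d_p^2}{r^2+d_p^2}\,\nabla d_p\otimes\nabla d_p\Big].$$
The bracket has trace at least $1/2$ on $\Pi$. So every term with $d_p\le r_0/2$ contributes negatively to (3). There are $O(r^{7-n})$ other terms, each with Hessian $O(r^{n-4})$.

If $\operatorname{dist}(\cdot,P)\le r_0/2$, the nearest point of $P$ now gives (3). Otherwise $r^{-2}\delta_P^{2-n}=O(r^3)$, and (3) again holds. The same count of terms proves the last assertion. ∎

The next lemma is a local form of Gromov's mean convex smoothing [G1].

**Lemma 3.** *Let $E$ be a compact $\Lambda$-minimizer in $M$ with smooth regular part. Let $U$ be an open neighbourhood of $\operatorname{Sing}E$, and let $\lambda\ge0$. Suppose that $H\ge\lambda+2$ on the regular part of $\partial E\cap U$. Then there is a domain $\Omega$ that agrees with $E$ outside a compact subset of $U$ and has $H>\lambda$ on $\partial\Omega\cap U$.*

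*Proof.* Call a smooth function $G$ *admissible* if $\operatorname{tr}_\Pi\nabla^2G>\lambda|\nabla G|$ for all hyperplanes $\Pi$. Regular sublevel sets of admissible functions have $H>\lambda$.

We use the regularized maximum [D, Lemma I.5.18]. It is a smooth convex function, as close as we wish to the maximum. Its partial derivatives are non-negative and sum to $1$. It does not depend on arguments that lie below the maximum by more than a prescribed small amount. By the chain rule, it preserves admissibility.

Choose open sets $\operatorname{Sing}E\subset U_0\Subset U_1\Subset U_2\Subset U$, and let $d=\operatorname{dist}(\cdot,\partial E)$ on $E$. For small $t$, the function $d$ is smooth near $\{d\le2t\}\setminus U_0$. Put
$$O_t=U_2\cap\{t/2<d<2t\},\qquad\kappa=\lambda+1+4n/t,\qquad F=e^{-\kappa d}.$$

*Admissible lower supports.* Let $x\in O_t$. A nearest point $y\in\partial E$ lies in $U$ and is regular by (F1). Take a small hypersurface tangent to $\partial E$ at $y$, lying outside $\operatorname{int}E$, whose principal curvatures at $y$ are smaller by $1/n$. The distance $u$ to this hypersurface is smooth near $x$, and
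$$d\le u\le d_y,\qquad\text{with equality at }x.$$
Hence $\nabla^2u\le(4/t)g$ at $x$. The Riccati equation gives $-\Delta u(x)\ge\lambda+1-Ct>\lambda$.

Let $\Pi$ have unit normal $\cos\theta\,\nabla u+\sin\theta\,e$, where $e\perp\nabla u$ is a unit vector. At $x$,
$$\frac{\operatorname{tr}_\Pi\nabla^2e^{-\kappa u}}{|\nabla e^{-\kappa u}|}=\cos^2\theta\,(-\Delta u)+\sin^2\theta\,\big(\kappa-\Delta u+\nabla^2u(e,e)\big)>\lambda.$$
So $e^{-\kappa u}$ is admissible near $x$ and touches $F$ from below at $x$. In particular, $F$ is admissible wherever it is smooth in $O_t$.

*Gluing.* Let $C_t=\bar U_0\cap\{3t/4\le d\le3t/2\}$. For each $x\in C_t$, choose a small ball $B_\varrho(x)\Subset O_t\cap U_1$ and a small $\eta>0$ such that
$$G_x=e^{-\kappa u}+\eta(\varrho^2/4-d_x^2)$$
is admissible on that ball. Then $G_x>F$ near $x$, and $G_x<F$ near $\partial B_\varrho(x)$.

Finitely many of the sets $\{G_x>F\}$ cover $C_t$. Let $F'$ be a sufficiently fine regularized maximum of $F$ and these $G_x$. Then $F'=F$ outside $U_1$, and $F'$ is as uniformly close to $F$ as we wish. Near $C_t$ the argument $F$ drops out. Hence $F'$ is smooth and admissible on $U_2\cap\{3t/4<d<3t/2\}$.

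Choose $t'$ close to $t$ such that $e^{-\kappa t'}$ is a regular value of $F'$. Choose $\omega\in C_c^\infty(U;[0,1])$ with $\omega=1$ on $U_2$. Define $\Omega\subset E$ by
$$F'\le e^{-\kappa t'}\ \text{ in }U_2,\qquad d\ge t'\omega\ \text{ outside }U_1.$$
The two definitions agree on the overlap. In $U_2$ we have $H>\lambda$ by admissibility. Outside $U_1$, the boundary $\partial\Omega$ converges smoothly to $\partial E$ as $t\to0$. So a small $t$ works. ∎

## 3. Proof of Theorem D

Enlarge $K$ to a connected domain, and put $\gamma=\varepsilon/(1+\varepsilon)$.

**Step 1: the functional.** Choose a smooth proper function $\rho$, bounded below, with $|\nabla\rho|\le1$ and $\rho<0$ on $K$. Let $\eta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. On $D=\{\rho\le T\}$ define
$$h=\frac{\eta(\rho)}{\gamma\,(T'-\rho)}.$$
Take $T$ to be a large regular value of $\rho$, and then take $T'>T$ close to $T$. This gives
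$$|\nabla h|\le\gamma h^2+q/4\ \text{ on }D,\qquad h>|H_{\partial D}|+2\ \text{ on }\partial D.\tag{4}$$
Indeed, $|\nabla h|\le\gamma h^2$ where $\rho\ge1$, and $|\nabla h|=O(1/T)$ on the compact set $\{\rho\le1\}$.

Put $h_*=\max_Dh$. Choose $\alpha\in(0,1)$ with $3\alpha h_*+\alpha^2\le\min_Dq/4$. Choose a smooth function $\mu_0\le h-\alpha$ on $D$, with equality on $\{\rho\ge0\}$, such that $\mu_0<-|H_{\partial K}|$ on $\partial K$.

For smooth $\mu\le\mu_0$ that equals $\mu_0$ on a fixed collar of $\partial D$, we minimize
$$\mathcal A_\mu(E)=\operatorname{Per}(E)+\int_E\mu\qquad\text{over }K\subset E\subset D.$$
Minimizers exist by compactness.

Let $K_s$ be a small outer parallel set of $K$, let $D_s$ be a small inner parallel set of $D$, and let $\mathbf n$ be the outward unit normal field of the parallel hypersurfaces. The divergence theorem gives
$$\mathcal A_\mu(E\cup K_s)-\mathcal A_\mu(E)\le\int_{K_s\setminus E}(\operatorname{div}\mathbf n+\mu),\qquad
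\mathcal A_\mu(E\cap D_s)-\mathcal A_\mu(E)\le-\int_{E\setminus D_s}(\operatorname{div}\mathbf n+\mu).$$
The first integrand is negative and the second is positive. So every minimizer satisfies $K_s\subset E\subset D_s$, with $s>0$ independent of $\mu$.

Minimizers are therefore $\Lambda$-minimizers in $M$, where $\Lambda$ depends only on the fixed data and on $\sup|\mu|$. Their regular parts satisfy $H=-\mu$. Fix $\zeta\in C_c^\infty(\operatorname{int}D;[0,1])$ equal to $1$ near a compact set that contains all minimizers of $\mathcal A_{\mu_0}$.

**Step 2: nested minimizers.** If $n\le7$, take $P=\emptyset$, $\chi=1$ and $Y=0$ in what follows. No smoothing is then needed.

If $n\ge8$, use the constants of Lemma 2 to fix $a$, $\lambda$ and $L\ge2$ with
$$a\,c_n3^{2-n}=2h_*,\qquad\lambda=aC_n,\qquad\lambda L^{-4}\le\alpha/2.$$
Let $\beta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $r>0$ and finite $P\subset D$, put $d_P=\operatorname{dist}(\cdot,P)$ and
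$$\beta_P=1-\prod_{p\in P}\Big(1-\beta\Big(\frac{d_p}{Lr}\Big)\Big),\qquad\mu_P=\mu_0-(h_*+\lambda+2)\,\zeta\,\beta_P.$$
The functions $\mu_P$ decrease as $P$ grows. They are bounded independently of $P$ and $r$, so one $\Lambda$ works for all their minimizers. Below, $C$ denotes constants independent of $r$.

Start with $P_0=\emptyset$ and a minimizer $E_0$ for $\mu_0$. Suppose $E_j$ has a singular point at distance at least $r$ from $P_j$. Add that point to $P_j$ to form $P_{j+1}$, and choose a minimizer $E_{j+1}\supset E_j$ for $\mu_{P_{j+1}}$. Such a choice is possible because, for $\mu'\le\mu$,
$$\mathcal A_{\mu'}(E\cup E')+\mathcal A_\mu(E\cap E')\le\mathcal A_{\mu'}(E')+\mathcal A_\mu(E).$$
Thus the union of a minimizer for $\mu$ and a minimizer for $\mu'$ is a minimizer for $\mu'$.

The sets $P_j$ are $r$-separated in the compact set $D$, so the process stops. Its final pair $(P,E)$ satisfies
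$$\operatorname{Sing}E\subset U:=\{d_P<r\}.$$

The family $\{E_j\}$ is totally ordered, so Lemmas 1 and 2 apply to $P$, with $r_0$ independent of $r$. In particular $\#P\le Cr^{7-n}$, and hence $\|\mu_P-\mu_0\|_{L^1}\le Cr^7$.

Every limit of the sets $E$ as $r\to0$ therefore minimizes $\mathcal A_{\mu_0}$. By (F2), $\zeta=1$ on $\partial E$ for small $r$. On the regular part of $\partial E$ we then have
$$H\ge\alpha-h\ \text{ everywhere},\qquad H\ge\lambda+2\ \text{ where }d_P\le Lr.$$
For small $r$, the set $U$ misses $K$. Apply Lemma 3 to $E$ and $U$, and let $\Omega$ be the component of the resulting domain that contains $K$.

**Step 3: the function $b$.** Put
$$Y=ar\nabla W_{P,r},\qquad\chi=\min\{1,(d_P/r-1)_+\},\qquad b=h\chi+\langle Y,\nu\rangle.$$
By Lemma 2,
$$|Y|\le\lambda\delta_P^{-4},\qquad\operatorname{div}Y\le-\frac{ac_n}r\,\delta_P^{2-n}+Cr^4.\tag{5}$$

On $\partial\Omega\cap\{d_P\le Lr\}$ we have $H>\lambda\ge-b$. On the rest of $\partial\Omega$ we have $\chi=1$ and $|Y|\le\alpha/2$, so $H+b\ge\alpha/2$. Thus $H+b>0$.

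The field $Y$ is supported in a fixed compact set, and $\int_M\operatorname{div}Y=0$. Hence, for small $r$,
$$\int_{\partial\Omega}b\ge\int_\Omega\operatorname{div}Y\ge-\int_M(\operatorname{div}Y)_+\ge-Cr^4>-\varepsilon.$$

**Step 4: the inequality.** Let $w\ge0$ be Lipschitz and zero on $K$. For $t>0$, comparing $E$ with $E\setminus\{w>t\}$ gives
$$\mathcal H^{n-1}(\partial E\cap\{w>t\})+\int_{E\cap\{w>t\}}\mu_P\le\mathcal H^{n-1}(E\cap\{w=t\}).$$
Integrating in $t$ and using the coarea formula,
$$\int_{\partial E}w\le\int_E\big(|\nabla w|-\mu_Pw\big).\tag{6}$$

Given $\psi\in C^\infty(\Omega)$, extend it smoothly to $M$ so that it vanishes on the other components of the smoothed domain. Apply (6) to $w=h\chi\psi^2$. This function vanishes on $U$, so we may replace $E$ by $\Omega$ in (6). Add the divergence theorem for $\psi^2Y$, and use Young's inequality with $1/(1+\varepsilon)=1-\gamma$. This gives
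$$\int_{\partial\Omega}b\psi^2\le(1+\varepsilon)\int_\Omega|\nabla\psi|^2+\int_\Omega G\psi^2,$$
where
$$G=\chi|\nabla h|+h|\nabla\chi|-\mu_Ph\chi+\operatorname{div}Y+(1-\gamma)(h\chi+|Y|)^2.$$

Where $d_P\ge2Lr$, we have $\chi=1$, $\mu_Ph=h^2-\alpha h$ and $|Y|\le\alpha$. By (4) and (5), for small $r$,
$$G\le q/4+3\alpha h+\alpha^2+Cr^4\le q.$$

Where $d_P\le2Lr$, the choice of $a$ gives $h|\nabla\chi|\le\frac{ac_n}{2r}\delta_P^{2-n}$. Hence, for small $r$,
$$G\le C-\frac{ac_n}{2r}(1+2L)^{2-n}<0.$$

This proves (1). Finally, replace the Lipschitz function $b$ by a slightly smaller smooth function. ∎

## 4. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Put $a=2(n-1)/(n-2)>2$. Choose a connected domain $K_1$ with $K$ in its interior. Choose a smooth $\eta\ge0$ supported in $K_1$ with $\int\eta=1$, and a smooth integrable function $q_0$ with $0<q_0\le R/8$.

For $j\ge2$, apply Theorem D to $K_1$ with $q=q_0/j$ and $\varepsilon=1/j$. On the resulting domain $\Omega_j$,
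$$Q_j(\psi):=\int\big(a|\nabla\psi|^2+2q\psi^2\big)-\int_{\partial\Omega_j}b\psi^2\ \ge\ \int\big(\tfrac12|\nabla\psi|^2+q\psi^2\big).$$
So $Q_j$ has a minimizer $\psi_j$ subject to $\int\eta\psi^2=1$. By elliptic regularity and the maximum principle, we may take $\psi_j$ smooth and positive. It satisfies
$$-a\Delta\psi_j+2q\psi_j=\lambda_j\eta\psi_j,\qquad a\,\partial_\nu\psi_j=b\psi_j,\qquad0<\lambda_j\le Q_j(1)\le\frac{1+2\int q_0}j.$$
Consequently
$$-2a\Delta\psi_j+R\psi_j=(R-4q+2\lambda_j\eta)\psi_j>0,\qquad a\,\partial_\nu\psi_j+H\psi_j=(b+H)\psi_j>0.$$
These inequalities say that $\psi_j^{4/(n-2)}g$ has $R>0$ and $H>0$.

Moreover, $\int|\nabla\psi_j|^2\le2\lambda_j\to0$. By the Poincaré inequality and interior elliptic estimates, $\psi_j\to1$ smoothly on compact subsets of $\operatorname{int}K_1$. Fix a cutoff $\omega\in C_c^\infty(\operatorname{int}K_1)$ equal to $1$ near $K$. For large $j$, the conformal factor $\omega+(1-\omega)\psi_j$ still gives $R>0$. This proves the first assertion.

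A PSC metric with $H>0$ can be deformed, within any prescribed neighbourhood of the boundary, to a PSC metric whose double is smooth ([BH], refining [GL]). This proves the second assertion. ∎

*Proof of Corollary C.* We may assume that $M$ is non-compact. Apply Theorem B to a compact set whose interior contains every point where $f$ is not locally constant. Then $f$ is constant on each component of $\partial\Omega$. Extend $f|_\Omega$ over the second half of the double by a map into a finite union of smooth arcs. This does not change the degree. ∎

## 5. Descent with a diameter bound

Put $a_n=4+4/n$. Call a Riemannian $n$-manifold $X$ *$\sigma$-positive* if
$$Q_X(\psi):=\int_X\big(a_n|\nabla\psi|^2+R\psi^2\big)\ge\sigma\int_X\psi^2\qquad\text{for all }\psi\in C_c^\infty(X).$$

A *$k$-cube of size $L$* is an oriented Riemannian manifold $X$ without boundary, together with a proper smooth map $f:X\to(-L,L)^k$ such that $|\nabla f_i|\le1$. It need not be complete or connected. Its *fibre class* is the homology class of a regular fibre. A $0$-cube is a closed oriented manifold, possibly empty.

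**Proposition 4.** *Let $(X^n,g,f)$ be a $\sigma$-positive $k$-cube of size $L$, where $k\ge1$, $1\le n-k\le6$ and $\sigma L^2\ge64\pi^2$. Then there is a $(\sigma/8)$-positive $(k-1)$-cube $(X',g',f')$ of size $L/8$, where $X'$ is an embedded hypersurface of $X$ and $g'\ge g|_{X'}$. The inclusion maps the fibre class of $X'$ to that of $X$, up to sign.*

*Proof.* **Step 1: a weighted bubble.** Let $X_1=\{|f|_\infty<3L/4\}$. On each component of a domain containing $\bar X_1$ in its interior, take the positive first Dirichlet eigenfunction $u$ of $-a_n\Delta+R$. Then $\varphi=\frac{a_n}2\log u$ satisfies
$$R-2\Delta\varphi-\tfrac n{n+1}|\nabla\varphi|^2\ge\sigma.\tag{7}$$

Choose $\ell\in(L/4,L/2)$ and $t_0\in(-\ell,\ell)$ such that $\pm\ell$ and $t_0$ are regular values of $f_k$. On $\{|f_k|\le\ell\}$ put $h=-4\theta\tan(\theta f_k)$, with $\theta$ slightly less than $\pi/(2\ell)$. Then
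$$\sigma+\tfrac12h^2-2|\nabla h|\ge\sigma-8\theta^2\ge\sigma/2.\tag{8}$$

Put $E_0=\{f_k\le t_0\}$. Minimize
$$\int_{\partial^*E\cap\bar X_1}e^\varphi-\int(1_E-1_{E_0})\,he^\varphi$$
over sets with $\{f_k\le-\ell\}\subset E\subset\{f_k\le\ell\}$ that agree with $E_0$ outside $X_1$.

If $\theta$ is close enough to $\pi/(2\ell)$, then $|h|$ exceeds the absolute weighted mean curvature, in $\bar X_1$, of the levels of $f_k$ near $\pm\ell$. The comparison of Section 3, Step 1, with the field $e^\varphi\nabla f_k/|\nabla f_k|$, then keeps $\partial E$ away from $\{f_k=\pm\ell\}$.

Write $\bar f=(f_1,\dots,f_{k-1})$. Let $\Sigma$ be the regular part of $\partial E\cap\{|\bar f|_\infty<L/2\}$. Let $S$ be the compact set $\operatorname{Sing}E\cap\{|\bar f|_\infty\le L/2\}$.

**Step 2: stability.** Let $\mathrm{II}$ be the second fundamental form of $\Sigma$. The first and second variations give $H+\varphi_\nu=h$ and
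$$\int_\Sigma e^\varphi\big(|\nabla v|^2-Jv^2\big)\ge0,\qquad J=|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)-\nabla^2\varphi(\nu,\nu)+h_\nu,$$
for $v\in C_c^\infty(\Sigma)$. By the Gauss equation,
$$2J=R-R_\Sigma+|\mathrm{II}|^2+H^2-2\Delta\varphi+2\Delta_\Sigma\varphi+2H\varphi_\nu+2h_\nu.$$
Cauchy–Schwarz gives $\varphi_\nu^2=(h-H)^2\le(n+1)\big(\frac{h^2}2+\frac{H^2}{n-1}\big)$. Therefore
$$|\mathrm{II}|^2+H^2+2H\varphi_\nu+\tfrac n{n+1}\varphi_\nu^2\ \ge\ h^2+\frac{H^2}{n-1}-\frac{\varphi_\nu^2}{n+1}\ \ge\ \frac{h^2}2.$$
With (7) and (8), this yields
$$2J\ge\frac\sigma2-R_\Sigma+2\Delta_\Sigma\varphi+\frac n{n+1}|\nabla_\Sigma\varphi|^2.$$

Substitute $v=e^{-\varphi/2}\psi$ and integrate the term $\Delta_\Sigma\varphi$ by parts. With $p=2(n+1)/(n-1)$, we get
$$\int_\Sigma\Big(2|\nabla\psi|^2+2\psi\langle\nabla\psi,\nabla_\Sigma\varphi\rangle-\frac1p\psi^2|\nabla_\Sigma\varphi|^2+R_\Sigma\psi^2\Big)\ge\frac\sigma2\int_\Sigma\psi^2.$$
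Since $2+p=a_{n-1}$ and $p\ge2$, completing the square gives
$$Q_\Sigma(\psi)\ge\frac\sigma2\int_\Sigma\psi^2+2\int_\Sigma|\nabla\psi-\psi\xi|^2,\qquad\xi=\nabla_\Sigma\varphi/p.\tag{9}$$
Both $\xi$ and $H$ are bounded on $\Sigma$.

**Step 3: blowing up $S$.** If $S=\emptyset$, put $U=1$ and $g'=g|_\Sigma$. Otherwise $m:=n-1\ge7$. Apply Lemma 2 with $Z=S$. For $j\ge2$ put $r_j=2^{-j}r_0$, and let $P_j$ be a maximal $r_j$-separated subset of $S$. The function
$$W=\sum_{j\ge2}r_j^{-2}W_{P_j,r_j}$$
is smooth off $S$.

Write $d=\operatorname{dist}(\cdot,S)$, so that $d\le\operatorname{dist}(\cdot,P_j)\le d+r_j$. Sum (2) and (3) over $j$, using the index with $d\le r_j<2d$ for the lower bound and for the negative term. Near $S$ this gives
$$cd^{-2}\le W\le Cd^{-2},\qquad|\nabla W|\le Cd^{-3},\qquad\Delta_\Sigma W\le-cd^{-4}+Cd^{-3}.$$
Hence, on all of $\Sigma$ and with new constants $c,C>0$,
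$$-\big(1+\tfrac2m\big)\Delta_\Sigma W-2|\xi||\nabla W|\ge cW^2-C,\qquad|\nabla W|\le C(1+W)^{3/2}.\tag{10}$$

Put $U=1+\epsilon W$, $g'=Ug|_\Sigma$, $\Gamma=\nabla_\Sigma\log U$ and $\psi'=U^{-(m-2)/4}\psi$. The quadratic form with gradient coefficient $\frac{4(m-1)}{m-2}=a_m+\frac8{m(m-2)}$ is conformally invariant. It follows that
$$Q_{(\Sigma,g')}(\psi')=Q_\Sigma(\psi)+\frac4m\int\psi\langle\nabla\psi,\Gamma\rangle-\frac{m-2}{2m}\int\psi^2|\Gamma|^2.$$
We also have
$$2|\nabla\psi-\psi\xi|^2\ge2\psi\langle\nabla\psi-\psi\xi,\Gamma\rangle-\tfrac12\psi^2|\Gamma|^2,\qquad
\int2\psi\langle\nabla\psi,\Gamma\rangle=\int\psi^2\Big(|\Gamma|^2-\frac{\Delta_\Sigma U}U\Big).$$
Combine these with (9). The total coefficient of $\psi^2|\Gamma|^2$ is $3/m>0$, so we may drop that term. By (10),
$$Q_{(\Sigma,g')}(\psi')\ge\int\psi^2\Big(\frac\sigma2+\frac{\epsilon(cW^2-C)}U\Big)\ge\frac\sigma8\int U\psi^2=\frac\sigma8\int(\psi')^2\,dv_{g'}.$$
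The second inequality holds for small $\epsilon$ because $U\ge1$ and $U^2\le2+2\epsilon^2W^2$. Thus $(\Sigma,g')$ is $(\sigma/8)$-positive.

**Step 4: the new cube.** If $k=1$, then $n\le7$. In this case $\Sigma$ is closed and homologous to a fibre, and we take $X'=\Sigma$.

If $k\ge2$, then $\dim S\le n-8<k-1$, so $\bar f(S)$ has measure zero. Choose $z\notin\bar f(S)$ with $|z|_\infty<L/8$ that is a regular value of $\bar f$ on $X$, on $\Sigma$, and on $\{f_k=-\ell\}$. Define
$$f'=\tfrac12(1+\delta\log U)(\bar f-z),\qquad X'=\{x\in\Sigma:|f'(x)|_\infty<L/8\}.$$
On $X'$ we have $|\bar f|_\infty<3L/8$, and $|f'|\to\infty$ at $S$. So $f':X'\to(-L/8,L/8)^{k-1}$ is proper.

By (10), $U^{-1/2}|\nabla\log U|$ is bounded. Hence, for small $\delta>0$,
$$|\nabla f_i'|_{g'}\le\tfrac12U^{-1/2}\big(1+\delta\log U+\delta L|\nabla\log U|\big)\le1.$$
Finally, the regular fibres $(f')^{-1}(0)$ and $f^{-1}(z,-\ell)$ together bound the compact manifold $E\cap\bar f^{-1}(z)\cap\{f_k\ge-\ell\}$. ∎

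**Corollary 5.** *For each $n\ge3$ there is a constant $D_n$ with the following property. Let $N^n$ be closed, oriented and $\sigma$-positive, with $\sigma>0$, and let $f:N\to T^{n-2}$ be smooth. Then the fibre class of $f$ is a sum of classes of smooth maps $S^2\to N$ whose images have diameter less than $D_n/\sqrt\sigma$.*

*Proof.* Pull back the cover $\mathbb R^{n-2}\to T^{n-2}$. The first eigenfunction of $-a_n\Delta+R$ lifts to a positive supersolution, so the cover is $\sigma$-positive. The lift of $f$ is proper and has bounded derivative. After scaling this lift, we obtain cubes of arbitrarily large size.

Apply Proposition 4 exactly $n-2$ times. We get a closed oriented surface $F$ with a $1$-Lipschitz map to $N$ that represents the fibre class. This surface is $\sigma'$-positive, where $\sigma'=8^{2-n}\sigma$. Testing with the indicator function of a component and using Gauss–Bonnet shows that each component is a sphere.

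Put $L=8\pi/\sqrt{\sigma'}$, and suppose that a component has diameter greater than $2L$. It then carries a smooth function $u$ with $|\nabla u|\le1$ whose range contains $[-L,L]$. So $u^{-1}(-L,L)$ is a $\sigma'$-positive $1$-cube. Its fibre class is non-zero, since it has intersection number $\pm1$ with a path from $\{u=-L\}$ to $\{u=L\}$.

Proposition 4 now gives a non-empty closed $1$-manifold that is $(\sigma'/8)$-positive. The test function $1$ shows that this is impossible. ∎

## 6. Proof of Theorem A

We first record a spectral version of corner smoothing, in the spirit of [Mi].

**Lemma 6.** *Let $\Omega$ be a compact Riemannian $n$-manifold with boundary, and let $\sigma>0$. Suppose that*
$$\int_\Omega\big(4|\nabla\psi|^2+R\psi^2\big)+2\int_{\partial\Omega}H\psi^2\ge2\sigma\int_\Omega\psi^2\qquad\text{for all }\psi\in C^\infty(\Omega).\tag{11}$$
*Let $N$ be a closed manifold obtained from finitely many copies of $\Omega$ by gluing corresponding boundary components in pairs, using the identity. Then $N$ has a smooth $\sigma$-positive metric for which the folding map $N\to\Omega$ is $2$-Lipschitz.*

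*Proof.* Near the gluing locus $\Sigma$, the glued metric is $ds^2+g_{|s|}$, and $\operatorname{tr}\partial_sg_s|_{s=0}=-2H$. Let $\kappa$ be a smooth even convex function with $\kappa(s)=|s|$ for $|s|\ge1$. Replace $|s|$ by $\kappa_t(s)=t\kappa(s/t)$.

As $t\to0$, the resulting smooth metrics converge uniformly to the glued metric. On $\{|s|\le t\}$, their scalar curvature is $R_t=2H\kappa_t''(s)+O(1)$. Since $\int\kappa_t''=2$, the trace inequality gives
$$\int_NR_t\psi^2\,dv_t=\int_{N\setminus\Sigma}R\psi^2+4\int_\Sigma H\psi^2+o(1)\|\psi\|_{H^1}^2,$$
uniformly in $\psi$.

Sum (11) over the copies of $\Omega$. Each component of $\Sigma$ is counted twice, so
$$Q_N(\psi)\ge2\sigma\|\psi\|_2^2+\tfrac4n\|\nabla\psi\|_2^2-o(1)\|\psi\|_{H^1}^2.$$
Now take $t$ small. ∎

*Proof of Theorem A.* If $M$ is closed, apply Corollary 5. So assume that $M$ is non-compact.

It suffices to treat large $K$. We may thus assume that $K$ contains all the $\partial B_i$, and that each $\beta_i$ is represented by a smooth map $f_i:M\to\mathbb R/\mathbb Z$ that vanishes on $B_i\setminus K$. Put $f=(f_1,\dots,f_k)$.

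**Cutting.** Apply Theorem D with $\varepsilon=1$ and $q=R/4$ to get a domain $\Omega$ with $K$ in its interior. Since $-H<b$, inequality (11) holds with $\sigma=\min_\Omega R/4$.

In case (b), we use $\sigma=\inf_MR/4$ instead. This value does not depend on $\Omega$, so we can choose $\Omega$ with
$$\operatorname{dist}(K,\partial\Omega)>2D_n/\sqrt\sigma.\tag{12}$$

Each component of $\partial\Omega$ lies either in $V$ or in some $B_i$. Give it the label $0$ in the first case, and one such label $i$ in the second. Let $\partial_0\subset V\setminus K$ be the union of the components labelled $0$.

After a homotopy near $\partial\Omega$ that preserves the vanishing conditions, $f$ is constant along the normal segments of a collar. Choose a regular value $z$ of both $f$ and $f|_{\partial\Omega}$, with all $z_i\ne0$. The properly embedded surface $f^{-1}(z)$ lies in $V\cup K$ and represents $\pm\tau$. Hence $F=f^{-1}(z)\cap\Omega$ has boundary in $\partial_0$ and represents $\pm\tau_K$.

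**Reflecting.** Let $e_0,\dots,e_k$ be the standard basis of $(\mathbb Z/2)^{k+1}$. Form
$$N=\big(\Omega\times(\mathbb Z/2)^{k+1}\big)/\!\sim,$$
where $(x,\gamma)\sim(x,\gamma+e_i)$ whenever $x$ lies in a boundary component labelled $i$. This is a closed manifold. We orient it by giving the copy indexed by $\gamma$ the sign $(-1)^{\sum\gamma_i}$, and we give it the metric of Lemma 6.

For $1\le i\le k$, define
$$\hat f_i(x,\gamma)=\begin{cases}f_i(x)&\text{if }\gamma_i=0,\\0&\text{if }\gamma_i=1.\end{cases}$$
This is well defined and smooth, because $f_i$ vanishes near the components labelled $i$. The fibre $\hat f^{-1}(z)$ is $F\times\{0,e_0\}$, the double of $F$.

Let $N_0=\Omega\cup_{\partial_0}\Omega'$, where $\Omega'$ is a second copy of $\Omega$. Map $N$ to $N_0$ by $(x,\gamma)\mapsto(x,\gamma_0)$. The composite
$$\Phi:H_2(N)\to H_2(N_0,\Omega')\cong H_2(\Omega,\partial_0)\to H_2(M,V\setminus K)$$
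sends the fibre class of $\hat f$ to $\pm\tau_K$.

By Corollary 5, that fibre class is a sum of classes of maps $u:S^2\to N$ whose images have diameter less than $D_n/\sqrt\sigma$. We may take these maps transverse to the gluing locus.

Fix such a map $u$, and let $\bar u:S^2\to\Omega$ be its composite with the folding map. Let $S_u\subset S^2$ be the preimage under $u$ of the union of the copies with $\gamma_0=0$. Then $S_u$ is a compact subsurface, $\bar u(\partial S_u)\subset\partial_0$, and
$$\Phi[u]=\bar u_*[S_u,\partial S_u].$$

**Proof of (a).** Each component of $S_u$ is the complement in $S^2$ of finitely many disjoint open discs $\Delta_j$. The map $\bar u$ is defined on all of $S^2$. So this component contributes
$$[\bar u]-\sum_j\big[\bar u|_{\bar\Delta_j}\big]$$
to $\Phi[u]$. This is a sum of a sphere and of discs with boundary in $V\setminus K$. Hence $\tau$ is spherical.

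**Proof of (b).** Suppose that $\partial S_u\ne\emptyset$. Then the connected set $\bar u(S^2)$ meets $\partial_0\subset V$. By (12) it misses $K$, which contains $\partial V$. So it lies in $V\setminus K$, and $\Phi[u]=0$.

Otherwise $S_u$ is empty or all of $S^2$, and $\Phi[u]$ is $0$ or $[\bar u]$. Thus $\tau_K$ comes from $\pi_2(M)$. ∎
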